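# The chromatic roots of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the empirical distribution of the complex roots of the chromatic polynomial of a random $d$-regular graph. For every sufficiently large fixed $d$ we prove that it converges to an explicit measure on the circle $|q-1|=d-1$. The exceptional probability is exponentially small, and the same limit holds under a growing girth constraint. For large $d$ this answers a question of Abért and Hubai for almost all regular graphs of large girth.

## 1. Introduction

Let $G$ be a simple $d$-regular graph on $[n]=\{1,\dots,n\}$. Its chromatic polynomial is

$$P_G(q)=\sum_{A\subset E(G)}(-1)^{|A|}q^{c(A)},$$

where $c(A)$ is the number of components of $([n],A)$. Denote the roots of $P_G$ by $q_1,\dots,q_n$ and put $\mu_G=\frac1n\sum_j\delta_{q_j}$. Throughout, $D=d-1$. Let $\mu_d$ be the law of $1-De^{i\varphi}$, where $\varphi\in[0,2\pi)$ has density

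$$\frac{dD\,(1-\cos\varphi)}{2\pi\,(D^2-2D\cos\varphi+1)}.\tag{1.1}$$

Equivalently, $2\sqrt D\cos(\varphi/2)$ has the Kesten–McKay law. We prove the following.

**Theorem 1.1.** *There is an absolute constant $d_0$ with the following property. Fix $d\ge d_0$, and let $G$ be uniformly distributed over the simple $d$-regular graphs on $[n]$, with $dn$ even. For every bounded continuous $f:\mathbb C\to\mathbb R$ and every $\delta>0$ there is $c>0$ such that, for all large $n$,*

$$\Pr\Big\{\Big|\int f\,d\mu_G-\int f\,d\mu_d\Big|>\delta\Big\}\le e^{-cn}.$$

**Theorem 1.2.** *The same conclusion holds if $G$ is uniformly distributed over the $d$-regular graphs on $[n]$ of girth greater than $g(n)$, provided that $D^{2g(n)-1}=o(n)$.*

**Remark 1.3.** Abért and Hubai [1] asked whether $\mu_{G_n}$ converges weakly along $d$-regular graphs with girth tending to infinity. They proposed to regard the limit as the chromatic measure of the $d$-regular tree. For $d\ge d_0$, Theorem 1.2 proves convergence outside an exponentially small fraction of these graphs, and it shows that $\mu_d$ is the only possible universal limit. We do not prove convergence along every such sequence, and we do not treat $d<d_0$. The theorems allow $o(n)$ roots to stay away from the circle.

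Most rigorous work on the chromatic roots of bounded degree graphs concerns zero-free regions. Sokal [13] proved that all roots satisfy $|q|<7.97d$. Jenssen, Patel and Regts [11] reduced the constant to $5.94$. Bencs and Regts [4] reduced it to $4.25$, and to $3.60$ for large girth. Abért and Hubai [1] proved that the holomorphic moments of $\mu_G$ converge along locally convergent sequences. These moments do not determine the measure, and they showed that weak convergence can fail for general sequences. For random graphs the roots were studied numerically in [14] and by a nonrigorous saddle point method in [9]. The work closest to ours is that of Bencs and Csikvári [2], who found the growth rate of $|P_G(q)|$ for real $q<0$ and regular graphs with few short cycles. To our knowledge, no limit law was previously proved for the chromatic roots of random regular graphs of any fixed degree $d\ge3$.

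We use logarithmic potentials. Put $x=1-q$ and

$$U_G(x)=\frac1n\log|P_G(1-x)|.$$

The limit of $U_G$ is known at $x=\infty$ and, by [2], at $x=2$. By the maximum principle it is then enough to prove a sharp upper bound for $U_G$ on the circle $|x|=D$. There the terms of $P_G$ cancel to exponential order, and the main difficulty is to preserve this cancellation.

We expand $P_G$ around the matching sum introduced in [2]. The expansion is in the spirit of the loop series of Chertkov and Chernyak [8]. It reduces the problem to a model with finitely many colours, whose second moment is a Gaussian integral. Such integral representations for regular graphs are standard; see, for example, [6]. The use of complex second moments together with Jensen's formula to control zeros of random partition functions appears in work of Bencs, Huang, Lee, Liu and Regts [3]; see also [7] for zero-free regions on random regular graphs.

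Section 2 contains the expansion, and Section 3 treats the potential of $\mu_d$. The second moment is estimated in Section 4, and the theorems are proved in Section 5. Auxiliary results are collected in the Appendix.

We write $v(H)$, $e(H)$, $c(H)$ for the numbers of vertices, edges and components of a graph $H$. Norms of vectors and matrices are Euclidean. The positive constants $C,c$ may change from line to line and, unless indicated, do not depend on $d$, $n$, $x$ or the number of colours. The degree $d$ is always assumed large enough.

## 2. An expansion of $P_G(q)$

Call a subgraph a *core* if all its degrees are at least $2$; the empty subgraph is a core. For $S\subset[n]$ put

$$M(S)=\sum_{\mathfrak m}(-x)^{|\mathfrak m|}(x+D)^{n-|S|-2|\mathfrak m|},$$

where $\mathfrak m$ runs over the matchings of $G-S$.

**Lemma 2.1.** *With $H$ running over the cores of $G$ and $H'$ over the components of $H$,*

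$$(-1)^nP_G(q)=\sum_H M(V(H))\prod_{H'}\Big(q(-1)^{e(H')-v(H')}-2\cdot 1_{\{H'\text{ is a cycle}\}}\Big).\tag{2.1}$$

*Proof.* In $(-1)^nP_G(q)$, a component of $A$ with $v$ vertices and $e$ edges has weight $q(-1)^{e-v}$. In particular, a tree has weight $z=-q=x-1$.

Fix the maximal core $H$ of $A$, and put $S=V(H)$. The remaining edges form an arbitrary spanning forest whose trees each meet $S$ at most once. Each tree avoiding $S$ has weight $z$. As in [2], we write this weight as $z$ times the number of vertices minus $z$ times the number of edges. Thus we mark in each such tree either a vertex, with weight $z$, or an edge, with weight $-z$.

Let $T$ consist of $S$, the marked vertices and the endpoints of the marked edges. Deleting the marked edges leaves an arbitrary forest rooted at $T$. By the matrix-tree theorem, the number of these forests is the principal minor of the Laplacian on $[n]\setminus T$. Expanding this minor gives weight $d$ to a fixed vertex, $-1$ to an edge and $-2$ to a cycle.

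Altogether, a single vertex has weight $z+d=x+D$, an edge has weight $-z-1=-x$, and a cycle has weight $-2$. Adding these cycles to $H$ gives (2.1). $\square$

For $S\subset[n]$ let $\chi(S)=\sum(-1)^{e(H)-|S|}$, summed over the cores with vertex set $S$. Let $\kappa\ge3$ be an absolute constant, to be fixed in Section 5, and put $J=\kappa n/d$. Define

$$Z_k(S)=\sum_{S_1,\dots,S_k}\chi(S_1)\cdots\chi(S_k)\,M(S\cup S_1\cup\dots\cup S_k),\tag{2.2}$$

where $S_1,\dots,S_k$ are disjoint subsets of $[n]\setminus S$, each of size at most $J$.

A *large triple* $(S,I,F)$ consists of a set $S$ with $|S|>J$, an independent set $I\subset S$, and a set $F$ of edges inside $S$ such that each vertex of $S\setminus I$ lies in at most one edge of $F$. Note that $|F|\le|S|$.

**Lemma 2.2.** *Let $|x|=D$ and $k_0\ge1$. Then*

$$|P_G(q)|\le C(d,k_0)\sum_{0\le j\le k\le k_0}\sum_H(d+k_0+2)^{c(H)}\sum_{(S_i,I_i,F_i)_{i\le j}}\big|Z_{k-j}(V(H)\cup S_1\cup\dots\cup S_j)\big|.\tag{2.3}$$

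*Here $H$ runs over the cores in which every component is a cycle or has at most $n/k_0$ vertices. The last sum is over large triples with $V(H),S_1,\dots,S_j$ disjoint.*

*Proof.* In (2.1), replace $q$ by a variable $k$ in the factors of the components with more than $n/k_0$ vertices. The result is a polynomial in $k$ of degree less than $k_0$. By Lagrange interpolation, its value at $k=q$ is a linear combination of its values at $k=0,\dots,k_0$, with coefficients bounded in terms of $d$ and $k_0$.

For such $k$, write the weight of a component as

$$k(-1)^{e-v}+\big[(q-k)(-1)^{e-v}1_{\{v\le n/k_0\}}-2\cdot1_{\{\text{cycle}\}}\big],$$

and expand the product. The components taking the bracket form $H$. Each other component receives one of $k$ colours. This gives the sum (2.2), with $S=V(H)$ and without the size restriction.

Now separate the colour classes of size greater than $J$. For these, expand

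$$\prod_{u\in S_i}\big(1-1_{\{\deg u\le1\}}\big)$$

in the definition of $\chi(S_i)$, and let $I_i$ be the set of vertices taking the term $1$. The alternating sum over edges inside $I_i$ vanishes unless $I_i$ is independent. Hence $|\chi(S_i)|$ is at most the number of large triples with first entry $S_i$. $\square$

## 3. Properties of the measure $\mu_d$

Define

$$U(x)=\begin{cases}\frac d2\log|x|-\left(\frac d2-1\right)\log|x-1|,&|x|\ge D,\\[2pt] D\log D-\left(\frac d2-1\right)\log|D^2-x|,&|x|\le D.\end{cases}$$

On $|x|=D$ we have $|D^2-x|=D|q|$. Thus the two expressions agree there, and

$$e^{U(x)}=|q|\,(D/|q|)^{d/2},\qquad d-2\le|q|\le d.\tag{3.1}$$

The function $U$ is harmonic off the circle. The jump of $r\partial_rU$ at $x=De^{i\varphi}$ is

$$1-(d-2)\operatorname{Re}\frac1{x-1}=\frac{dD(1-\cos\varphi)}{D^2-2D\cos\varphi+1}.$$

Hence $\frac1{2\pi}\Delta U$ is the image of $\mu_d$ under $q\mapsto1-q$.

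We need the following result of Bencs and Csikvári [2, Theorem 1.4]. Suppose that $G_n$ is $d$-regular on $n$ vertices and has $o(n)$ cycles of each fixed length. Then its number of acyclic orientations, which is $|P_{G_n}(-1)|$, satisfies

$$|P_{G_n}(-1)|^{1/n}\to\frac{(d-1)^{d-1}}{(d^2-2d-1)^{d/2-1}}=e^{U(2)}.\tag{3.2}$$

**Lemma 3.1.** *Let $G_n$ be $d$-regular on $n$ vertices, with $n\to\infty$ along any subsequence. Suppose that the maximal number of vertex-disjoint cycles in $G_n$ is $o(n)$, and that*

$$\int_0^{2\pi}(U_{G_n}-U)_+(De^{i\varphi})\,d\varphi\to0.\tag{3.3}$$

*Then $\mu_{G_n}\to\mu_d$ weakly.*

*Proof.* We use the compactness theorem for subharmonic functions [10, Theorem 4.1.9]. A sequence that is locally bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function. In the second case the limit dominates the pointwise upper limit of the subsequence.

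Every cycle of length at most $g$ meets a maximal disjoint family of such cycles. Since the degrees are bounded, there are $o(n)$ of them, and (3.2) applies.

In $|x|<D$, the subharmonic function $U_{G_n}-U$ is bounded by the Poisson integral of its positive boundary part. By (3.3), every limit is therefore nonpositive. By (3.2), every limit vanishes at $x=2$. The maximum principle gives $U_{G_n}\to U$ in $L^1_{\rm loc}$ of the disc.

The same argument applies outside the disc, in the variable $1/x$. There $U_{G_n}-U$ vanishes at infinity, because $P_{G_n}$ is monic.

Finally, $|P_G(q)|\le2^{dn/2}(1+|q|)^n$, so the sequence $U_{G_n}$ is precompact in $L^1_{\rm loc}(\mathbb C)$. Hence it converges to $U$ in this space. Taking Laplacians proves the lemma. $\square$

## 4. The second moment

We work in the configuration model: $\mathcal G$ is a uniform pairing of the $dn$ half-edges, $d$ at each vertex. Fix $x=De^{2i\theta}$ with $|\theta|\le\pi/2$.

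We first extend $Z_k(S)$ to all pairings. Label every edge by an element of $\{0,*,1,\dots,k\}$, requiring label $0$ at all half-edges of $S$. A vertex outside $S$ whose $d$ labels form the word $\mathbf a$ has weight

$$\mathsf v_t(\mathbf a)=\begin{cases}x+D&\text{if all labels are }0,\\ i\sqrt D\,e^{i\theta}&\text{if one label is }*\text{ and the others are }0,\\ -t_\sigma i^r&\text{if }r\ge2\text{ labels equal a colour }\sigma\in[k]\text{ and the others are }0,\\0&\text{otherwise.}\end{cases}$$

Sum the product of these weights over all labelings. Keep the monomials of degree at most $J$ in each $t_\sigma$, and then put all $t_\sigma=1$. We call this last operation *truncation*. For simple graphs the result is (2.2), and in general we take it as the definition of $Z_k(S)$.

**Proposition 4.1.** *Fix $\kappa\ge3$ and let $d\ge d_0(\kappa)$. Let $F$ be a set of at most $2n$ disjoint pairs of half-edges belonging to vertices of $S$. Put $n'=n-|S|$ and $N=dn-2|F|$. Then, for $n\ge2$,*

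$$\mathbf E\big(|Z_k(S)|^2\,\big|\,F\subset\mathcal G\big)^{1/2}\le n^{C(d,k)}\,\mathcal B,$$

*where*

$$\mathcal B=|q|^{n'}\Big(\frac D{|q|}\Big)^{N/2}\max_{-2/3\le y\le0}(1+y)^{n'}e^{-yN/d}.$$

It is essential that $d_0$ does not depend on $k$. Note that $N\ge dn'$ and $dn/2\le N\le dn$.

### The Gaussian integral and its contour

Let $\Phi$ be a matrix indexed by $\{0,*,1,\dots,k\}$. Put

$$Q_2(\Phi)=\sum_{a,b}\Phi_{ab}^2,\qquad W(\Phi)=\sum_{\mathbf a,\mathbf b}\mathsf v_t(\mathbf a)\,\overline{\mathsf v_{\bar t'}(\mathbf b)}\prod_{j=1}^d\Phi_{a_jb_j}.$$

Let $\Pi(\Phi)$ be the truncation of $W^{n'}\Phi_{00}^{N-dn'}$ in all the variables $t_\sigma,t'_\tau$. It is homogeneous of degree $N$. Given $F$, the remaining $N$ half-edges are uniformly paired. Wick's formula therefore gives

$$\mathbf E\big(|Z_k(S)|^2\,\big|\,F\subset\mathcal G\big)=\frac{\mathbf E\,\Pi(\Phi)}{(N-1)!!},\tag{4.1}$$

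where $\Phi$ has independent standard real Gaussian entries.

If $\Phi_{00}\ne0$, write

$$\Phi=\Phi_{00}\begin{pmatrix}1&w'^{T}\\ w&ww'^{T}+K\end{pmatrix},\qquad w=(m,u_1,\dots,u_k),\quad w'=(m',u_1',\dots,u_k').\tag{4.2}$$

For real $\Phi$ put $\rho=d(\|w\|^2+\|w'\|^2+\|K\|^2)$, with $\rho=\infty$ if $\Phi_{00}=0$. Let $L=64\kappa$, and let $\rho_0$ be a large constant, chosen in Lemma 4.4 in terms of $\kappa$ only. Define

$$B_0=D-e^{2i\theta},\qquad\gamma=\tfrac13\arg B_0.$$

Then $|B_0|=|q|$ and $|\gamma|\le C|\sin\theta|/d$.

We deform the real unit sphere of matrices. Where $\rho\le\rho_0$, keep $\Phi_{00}$ and $K$ fixed in (4.2), and substitute

$$m\mapsto m+\frac{i\cos\theta}{\sqrt D},\qquad u_\sigma\mapsto e^{i\gamma}u_\sigma.\tag{4.3}$$

Make the complex conjugate substitution in $w'$. Where $\rho\ge2\rho_0$, make no change. In between, interpolate linearly in $w,w'$ using a smooth cutoff function of $\rho$.

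Call the resulting contour $\Gamma$, and label each of its points by the value of $\rho$ before deformation. On $\rho\le2\rho_0$ we have $Q_2/\Phi_{00}^2=1+O(1/d)$ throughout the deformation. By (4.1) and Lemma A.1, it is enough to bound the scale-invariant quantity $|\Pi|\,|Q_2|^{-N/2}$ on $\Gamma$.

To handle the truncation, let $p$ be a polynomial in one variable. Cauchy's inequalities give

$$\Big|\sum_{j\le J}p_j\Big|\le(n+2)\max_{t\in\mathcal A}|t|^{-J}|p(t)|.\tag{4.4}$$

Here $\mathcal A$ may be any circle $|t|=r\le1$. It may also be the set $\mathcal A_*=\{1\}\cup\{|t|=2\}$, as one sees by subtracting the terms with $j>J$ from $p(1)$.

We apply (4.4) to each of the $2k$ variables, choosing the sets $\mathcal A$ separately at each point of $\Gamma$. It remains to choose them so that, for all $t,t'$ in these sets,

$$e^{-J\ell}\,|W|^{n'}|\Phi_{00}|^{N-dn'}|Q_2|^{-N/2}\le\mathcal B^2,\qquad\ell=\sum_\sigma\log|t_\sigma|+\sum_\tau\log|t'_\tau|.\tag{4.5}$$

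### The region $\rho\le\rho_0$

In this subsection constants may depend on $\rho_0$ and $\kappa$. Put

$$\psi(a,b)=(a+b)^d-a^d-da^{d-1}b,\qquad Q(w)=1+w^Tw,$$

$$\mathcal V(w)=x+D+id\sqrt D\,e^{i\theta}m-\sum_\sigma t_\sigma\psi(1,iu_\sigma).$$

Let $T(y)=1+y$ for $-1<y\le0$, and $T(y)=e^y$ for $y\ge0$. The function $\log T$ is concave. On $[-2/3,\infty)$ its derivative is at least $1$ and equals $1+O(y_-)$.

**Lemma 4.2.** *Let $w$ be the image under (4.3) of a real vector $(m^\circ,u^\circ)$ of squared norm at most $\rho_0/d$. Put $s_\sigma=d|u_\sigma|$ and $a_\sigma=dD|u_\sigma|^2/(2|q|)$. Assume that every colour is of one of the following types:*

1. *$s_\sigma<1$ and $t_\sigma=1$;*
2. *$s_\sigma<1$ and $|t_\sigma|=2$;*
3. *either $s_\sigma\ge1$ and $|t_\sigma|=1$, or $|t_\sigma|\le1/2$.*

*Let $a_+$ be the sum of the $a_\sigma$ of type 2, and put $y_1=\frac d2\log\frac{D|Q(w)|}{|q|}+3a_+$. Then there is $\Delta\in[0,C]$ such that*

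$$\max\{-0.6,-C\sqrt\Delta\}\le y_1\le C,\tag{4.6}$$

$$|\mathcal V(w)|/|q|\le T(y_1)-c\Delta,\tag{4.7}$$

$$\|\nabla\mathcal V(w)-d\,\mathcal V(w)w/Q(w)\|\le Cd^{3/2}\sqrt\Delta.\tag{4.8}$$

*Proof.* Write $\xi=-i\sqrt D\,m=\cos\theta+i\eta$, where $\eta$ is real and bounded. Put

$$\zeta=\eta-\sin\theta,\qquad\delta=|\xi|^2-1=\zeta^2+2\zeta\sin\theta,$$

$$B=D-\xi^2,\qquad\mathcal V_0=e^{i\theta}(2D\cos\theta-d\xi),\qquad X=\mathcal V_0/B_0.$$

Direct calculation gives

$$X=1-\frac{id\zeta e^{i\theta}}{B_0},\qquad|X|^2=1+\frac{d^2\delta}{|q|^2},$$

$$|B|^2=|q|^2+2d\delta+\delta^2,\qquad\frac B{B_0}=1+\frac{2(X-1)}d+\frac{\zeta^2}{B_0}.$$

Let $a=\sum a_\sigma$ and $A=ae^{-i\gamma}$. Put $\nu_\sigma=s_\sigma^2$ for type 1 and $\nu_\sigma=1$ otherwise. Let $\nu$ be the average of the $\nu_\sigma$ with weights $a_\sigma/a$. If $a=0$, take $\nu=0$ here and $h=1$ below. We shall prove the lemma with

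$$\Delta=\delta^2+a^2+a\zeta^2+a\nu.$$

The quantities $X,a,\Delta$ are bounded, and

$$|\gamma\zeta|\le C(|\delta|+\zeta^2)/d,\qquad\operatorname{Re}(X-1)=O(|\delta|+\zeta^2).\tag{4.9}$$

By Taylor's formula, $-\psi(1,iu)=\frac12dDu^2g(u)$, where

$$g(u)=\int_0^12(1-r)(1+iru)^{d-2}\,dr.$$

Since $\arg B_0=3\gamma$, we obtain

$$\frac{\mathcal V}{B_0}=X+e^{-i\gamma}\sum_\sigma a_\sigma t_\sigma g(u_\sigma),\qquad\frac{DQ}{B_0}=\frac B{B_0}+\frac{2A}d.$$

Expand the logarithm of the second expression. We have $\frac d2\log|B/B_0|=\frac12(|X|^2-1)+O(\delta^2/d)$. By (4.9), $\operatorname{Re}(AB_0/B)=\operatorname{Re}A+O(\Delta/d)$. Hence

$$y_1=\tfrac12(|X|^2-1)+\operatorname{Re}A+3a_++O(\Delta/d).\tag{4.10}$$

This proves (4.6).

To prove (4.7), put $h_\sigma=1+e^{-i\gamma}(t_\sigma g(u_\sigma)-1)$. We claim that

$$|h_\sigma|\le1-c\nu_\sigma\ \text{ for types 1 and 3},\qquad|h_\sigma|\le3\ \text{ for type 2},\qquad|h_\sigma-1|^2\le C\nu_\sigma.\tag{4.11}$$

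The function $g_\infty(s)=\int_0^12(1-r)e^{irs}dr$ is the characteristic function of a probability density, so $|g_\infty(s)|\le1-c\min\{1,s^2\}$. For type 1, the factor $e^{-i\gamma}$ cancels the rotation in the linear term of $g$. Therefore

$$h_\sigma=g_\infty((d-2)u_\sigma^\circ)+O(s_\sigma^2/d).$$

For the other types, $h_\sigma=t_\sigma g(u_\sigma)+O(1/d)$. Since $|1+iu_\sigma|\le1+C/d$, we have $|g(u_\sigma)|\le C(1+s_\sigma)/s_\sigma^2$, which is at most $1/2$ when $s_\sigma$ exceeds a constant. Below that constant, $g(u_\sigma)=g_\infty((d-2)u^\circ_\sigma)+O(1/d)$. These estimates prove (4.11).

Put $Y=X+\sum a_\sigma h_\sigma$. Then $\mathcal V/B_0=Y+(A-a)$ and $|Y-1|\le C(|\zeta|+a)$. The elementary inequality

$$|Y+z|\le|Y|+\operatorname{Re}z+2|z|(|Y-1|+|z|),$$

together with $|A-a|\le a|\gamma|$ and (4.9), yields

$$|\mathcal V|/|q|\le|X+ah|+3a_++\operatorname{Re}A-a+O(\Delta/d).\tag{4.12}$$

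Here $h=a^{-1}\sum a_\sigma h_\sigma$, summed over types 1 and 3. By (4.11), $|h|\le1-c\nu$ and $|h-1|^2\le C\nu$.

The quantity $\Xi=2|X|-2\operatorname{Re}(\bar Xh)$ is nonnegative. Since $|X-1|\ge|\zeta|$,

$$\Xi=|X-h|^2+1-|h|^2-(|X|-1)^2\ge c(\zeta^2+\nu)-(|X|-1)^2.$$

Moreover, $(|X|+a)^2-|X+ah|^2\ge a\Xi$. Thus $|X+ah|\le|X|+a-c'a\Xi$, where we take the constant $c'$ so small that $c'a\le1/4$. Combining this with (4.10) and (4.12), we get

$$|\mathcal V|/|q|\le1+y_1-\tfrac14(|X|-1)^2-ca(\zeta^2+\nu)+O(\Delta/d).$$

Now $\delta^2\le C(|X|-1)^2$, and (4.10) gives $a^2\le C((y_1)_+^2+\delta^2+\Delta/d)$. Since $T(y)\ge1+y+y_+^2/2$, inequality (4.7) follows for large $d$.

For (4.8), note that

$$\frac{\mathcal V}{DQ}=\frac{\mathcal V_0}B+O(a)=1+O(|\zeta|+a),\qquad e^{i\theta}B-\xi\mathcal V_0=-De^{i\theta}\delta.$$

The $m$-component of the vector in (4.8) is therefore

$$id\sqrt D\Big(e^{i\theta}-\xi\frac{\mathcal V}{DQ}\Big)=O\big(d^{3/2}(|\delta|+a)\big).$$

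Its $\sigma$-component is

$$dDu_\sigma\Big(t_\sigma\int_0^1(1+iru_\sigma)^{d-2}dr-\frac{\mathcal V}{DQ}\Big)=O\big(d^{3/2}\sqrt{a_\sigma}\,(\sqrt{\nu_\sigma}+|\zeta|+a)\big).$$

Summing the squares proves (4.8). $\square$

**Lemma 4.3.** *Inequality (4.5) holds at the points of $\Gamma$ with $\rho\le\rho_0$, for a suitable choice of the sets $\mathcal A$.*

*Proof.* Normalize $\Phi_{00}=1$. For a colour $\sigma$, let $k_\sigma$ be $d$ times the norm of row $\sigma$ of $K$. If $k_\sigma\ge L$, choose the circle $|t_\sigma|=e^{-k_\sigma}$. For all other $t_\sigma$, choose $\mathcal A_*$ if $d|u_\sigma|<1$ and the unit circle otherwise. Apply the latter rule to every $t'_\tau$, using $u'_\tau$.

Lemma 4.2 applies to $(w,t)$ and to $(\bar w',\bar t')$. Denote the resulting quantities by $y_1,\Delta_1$ and $y_2,\Delta_2$. Put $\Delta=\Delta_1+\Delta_2$ and $y_0=(y_1+y_2)/2$. Let $\mathcal V'$ be the polynomial $\mathcal V$ with conjugate coefficients and parameters $t'$, evaluated at $w'$, and put $Q'=Q(w')$.

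Expand $W$ in powers of $K$. Only words containing a colour have two or more nonzero labels, so we have the exact identities

$$W=\mathcal V\mathcal V'+\frac1d\nabla\mathcal V^TK\nabla\mathcal V'+\sum_{\sigma,\tau}t_\sigma t'_\tau\,\psi\big((1+iu_\sigma)(1-iu'_\tau),K_{\sigma\tau}\big),$$

$$Q_2=QQ'+2w^TKw'+\|K\|^2.$$

Each term of the last sum in $W$ is at most $Cd^2|K_{\sigma\tau}|^2|t_\sigma|e^{k_\sigma}\le Cd^2|K_{\sigma\tau}|^2$ in modulus. Put

$$\iota=\frac{d\,w^TKw'}{QQ'}=O(\|K\|).$$

By (4.8),

$$W=\mathcal V\mathcal V'(1+\iota)+O\big(d^2\|K\|\sqrt\Delta+d^2\|K\|^2\big).$$

Using (4.6), (4.7) and the concavity of $\log T$, we obtain

$$|W|/|q|^2\le T(y_0)^2\exp\{\operatorname{Re}\iota-c\Delta+C\|K\|^2\}.\tag{4.13}$$

Put $\beta=d^2J/N\in[\kappa,2\kappa]$, and define $y$ by

$$2y=\frac d2\log\frac{D^2|Q_2|}{|q|^2}+\frac\beta d\,\ell.$$

A colour of type 2 contributes $(\beta/d)\log2\ge3a_\sigma$ to the last term. The rows with $k_\sigma\ge L$ together contribute at least

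$$-\frac{2\kappa}{dL}\sum k_\sigma^2\ge-\frac{d\|K\|^2}{32}.$$

The formula for $Q_2$ gives

$$\frac d2\log\Big|\frac{Q_2}{QQ'}\Big|=\operatorname{Re}\iota+\frac d2\|K\|^2+O(\|K\|^2).$$

Consequently $2y\ge2y_0+\operatorname{Re}\iota+d\|K\|^2/4$. In particular $y\ge-2/3$. By (4.6) and the properties of $\log T$,

$$2\log T(y)\ge2\log T(y_0)+\operatorname{Re}\iota-C|\iota|(\sqrt\Delta+|\iota|)+d\|K\|^2/4.$$

Comparison with (4.13) shows that $|W|\le|q|^2T(y)^2$ for large $d$. The left side of (4.5) is therefore at most

$$|q|^{2n'}(D/|q|)^N\big(T(y)^{n'}e^{-yN/d}\big)^2.$$

Since $N\ge dn'$, the last bracket is at most $1$ for $y\ge0$. This proves (4.5). $\square$

### The region $\rho>\rho_0$

**Lemma 4.4.** *If $\rho_0$ is large enough in terms of $\kappa$, then (4.5) holds at the points of $\Gamma$ with $\rho>\rho_0$, for a suitable choice of the sets $\mathcal A$.*

*Proof.* Here constants depend only on $\kappa$. Normalize $\|\Phi\|=1$, and put $R=1-|\Phi_{00}|^2$. We first check that, for large $d$,

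$$|Q_2|\ge1-6/d,\qquad dR\ge\min\{\rho_0/4,d/2\}.\tag{4.14}$$

If $\rho\le2\rho_0$, then $\|\operatorname{Im}(\Phi/\Phi_{00})\|^2\le3/d$ and $R\ge\rho/(2d)$. If $\rho>2\rho_0$, then $\Phi$ is real and $Q_2=1$. In that case either $R\ge1/2$, or (4.2) gives $\rho/d\le2R/(1-R)\le4R$. This proves (4.14).

Let $r_\sigma$ be the norm of row $\sigma$ of $\Phi$. Choose the circle $|t_\sigma|=e^{-4dr_\sigma}$ if $dr_\sigma\ge L$, and the unit circle otherwise. Choose the circles for $t'_\tau$ in the same way from the column norms $r'_\tau$. Then

$$-\ell\le8d^2R/L,\qquad e^{-J\ell}\le e^{ndR/8}.\tag{4.15}$$

Put $\lambda=\max\{|\Phi_{00}|,1/2\}\le e^{-R/2}$ and $\Omega=1+dR$. For nonzero labels $\sigma,\tau$, put

$$X_\sigma=2d|\Phi_{\sigma0}|,\qquad Y_\tau=2d|\Phi_{0\tau}|,\qquad Z_{\sigma\tau}=2d|\Phi_{\sigma\tau}|.$$

The sum of the squares of all these numbers is at most $4d\Omega$. We bound $|W|/\lambda^d$ term by term.

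The pairs of words containing colours $\sigma$ and $\tau$ contribute at most

$$|t_\sigma t'_\tau|\sum_{i+l\ge2,\ j+l\ge2}\frac{X_\sigma^iY_\tau^jZ_{\sigma\tau}^l}{i!\,j!\,l!}\le C(X_\sigma^2Y_\tau^2+Z_{\sigma\tau}^2).$$

Here we used $X_\sigma+Y_\tau+Z_{\sigma\tau}\le4d(r_\sigma+r'_\tau)$ and the choice of the circles. Similarly, the pairs in which only the first word contains a colour contribute at most

$$C\sum_\sigma\big(dX_\sigma^2+\sqrt d\,(Y_*X_\sigma^2+Z_{\sigma*}X_\sigma)\big).$$

The symmetric bound holds when only the second word contains a colour. The pairs without colours contribute at most

$$C\big(d^2+d^{3/2}(X_*+Y_*)+d(X_*Y_*+Z_{**})\big).$$

Summing, we get $|W|\le Cd^2\Omega^2\lambda^d$.

Now use (4.14), (4.15), $N\ge dn/2$ and $d-2\le|q|\le d$. The left side of (4.5) is at most

$$|q|^{2n'}(D/|q|)^N\big(C(1+dR)^2e^{-dR/8}\big)^n.$$

By (4.14), the last bracket is at most $1$ if $\rho_0$ and then $d$ are large enough. Taking $y=0$ in the definition of $\mathcal B$ proves (4.5). $\square$

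*Proof of Proposition 4.1.* Lemmas 4.3 and 4.4 and inequality (4.4) give $|\Pi|\,|Q_2|^{-N/2}\le(n+2)^{2k}\mathcal B^2$ on $\Gamma$. Apply Lemma A.1 to (4.1). Its constant is uniform in $\theta$, because $\Gamma$ depends smoothly on $\theta$. $\square$

## 5. Proof of the main theorems

Fix $0<\varepsilon<1/2$. We write $o_\varepsilon(1)$ for quantities that depend only on $d$ and $\varepsilon$ and tend to zero with $\varepsilon$. Take $k_0$ from Lemma A.2. Let $\mathcal T$ be the event that $\mathcal G$ gives a simple graph $G$ with the following two properties.

- (a) There are at most $\varepsilon n/\log(d+k_0+2)$ vertex-disjoint cycles.
- (b) Every subgraph $H$ whose components have at most $n/k_0$ vertices satisfies $e(H)\le v(H)+\varepsilon n$.

**Proposition 5.1.** *For $d\ge d_0$ and all large $n$, uniformly on $|x|=D$,*

$$\mathbf E\,|P_G(1-x)|1_{\mathcal T}\le\exp\{n(U(x)+o_\varepsilon(1))\}.$$

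*Proof.* On $\mathcal T$, every core $H$ in (2.3) satisfies

$$(d+k_0+2)^{c(H)}\le e^{\varepsilon n},\qquad v(H)\le e(H)\le v(H)+\varepsilon n.$$

We keep these restrictions and then drop the indicator of $\mathcal T$. We regard $H$ and the $F_i$ as sets of pairs of half-edges. Their total number of pairs is at most $2n$. Put

$$\alpha=v(H)/n,\qquad s_i=|S_i|,\qquad s=\sum s_i.$$

Condition on $H\cup F_1\cup\dots\cup F_j\subset\mathcal G$. By the Cauchy–Schwarz inequality and Proposition 4.1, the conditional expectation of the corresponding term is at most

$$n^{C(d,k_0)}\,\mathcal B\,\Pr\{\text{all }I_i\text{ are independent}\}^{1/2},\tag{5.1}$$

where the probability is also conditional.

We first estimate $\mathcal B$. Put $\vartheta=1-2\alpha/d$ and

$$\Lambda(\alpha)=(1-\alpha)\log(1-\alpha)-(d/2-\alpha)\log\vartheta.$$

Since $\vartheta-1+\alpha=(d/2-1)(1-\vartheta)\le-(d/2-1)\log\vartheta$, we have

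$$\sup_{y>-1}(1+y)^{1-\alpha}e^{-y\vartheta}=\Big(\frac{1-\alpha}\vartheta\Big)^{1-\alpha}e^{\vartheta-1+\alpha}\le e^{\Lambda(\alpha)}.$$

In the present application $n'=n-\alpha n-s$ and $N/d\le\vartheta n$. Also $1+y\ge1/3$ in the definition of $\mathcal B$, and $\sum|F_i|\le s$. Using (3.1), we obtain

$$\mathcal B\le e^{nU(x)}\,D^{-\alpha n}e^{n\Lambda(\alpha)}\,2^{\varepsilon n}(12/d)^s.\tag{5.2}$$

Next we sum over the large triples. Given $H\subset\mathcal G$, the probability that $\bigcup F_i\subset\mathcal G$ is at most $2/(dn)$ per pair. Put

$$r=ds_i/n>\kappa,\qquad b=d|I_i|/n.$$

There are at most $(6d/r)^{s_i}$ choices of $(S_i,I_i)$ with the given $s_i$. The set $F_i$ consists of a matching of some size $l$ in $S_i\setminus I_i$, together with at most one edge to $I_i$ from each other vertex of $S_i\setminus I_i$. The number of its choices, weighted by $2/(dn)$ per pair, is at most

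$$\sum_{l\le s_i/2}\frac{(s_ir)^l}{l!}(1+2b)^{s_i-2l}\le3^{s_i}(1+2b+\sqrt r)^{s_i}.$$

At least $d|I_i|-s_i$ half-edges at $I_i$ remain unpaired. If $b\ge2$, this number is at least $bn/2$. By Lemma A.3, the square root in (5.1) then supplies the factor $\exp\{-s_ib^2/(64r)\}$. For all $b\ge0$ and $r\ge1$,

$$(1+2b+\sqrt r)\exp\{-1_{\{b\ge2\}}\,b^2/(64r)\}\le C\sqrt r.$$

Including the factor $(12/d)^{s_i}$ from (5.2), the total contribution of the $i$th triple, for given $s_i$, is at most $(C/\sqrt r)^{s_i}$. This constant $C$ is absolute and does not depend on $\kappa$. We now fix $\kappa=\max\{3,C^2\}$, which also fixes $d_0$. The sum over all large triples then costs at most $n^{k_0}$.

Finally, by Lemma A.4 the expected number of cores $H$ with given $v(H)$ and $e(H)$ is at most $D^{\alpha n}e^{-n\Lambda(\alpha)+no_\varepsilon(1)}$. This cancels the corresponding factors in (5.2). The remaining sums have only polynomially many terms. $\square$

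*Proof of Theorem 1.1.* Apply Proposition 5.1, Fubini's theorem, Markov's inequality and Lemma A.2. Outside an event of probability at most $2e^{-n}+e^{-\varepsilon n}$, a simple pairing belongs to $\mathcal T$ and satisfies

$$\frac1{2\pi}\int_0^{2\pi}e^{n(U_G-U)(De^{i\varphi})}\,d\varphi\le e^{no_\varepsilon(1)}.$$

Since $e^{nz_+}\le1+e^{nz}$, Jensen's inequality gives

$$\frac1{2\pi}\int_0^{2\pi}(U_G-U)_+(De^{i\varphi})\,d\varphi\le o_\varepsilon(1)+\frac{\log2}n.\tag{5.3}$$

Given $f$ and $\delta$, there is $\varepsilon>0$ such that, for large $n$, property (a) and (5.3) imply $|\int f\,d\mu_G-\int f\,d\mu_d|\le\delta$. Otherwise a sequence of counterexamples with $\varepsilon\to0$ and $n\to\infty$ would contradict Lemma 3.1.

For fixed $d$, the pairing is simple with probability bounded away from zero, and conditionally on this $G$ is uniform [5]. The theorem follows. $\square$

*Proof of Theorem 1.2.* McKay, Wormald and Wysocka [12] proved that, if $g\ge3$ and $D^{2g-1}=o(n)$, a uniform $d$-regular graph has girth greater than $g$ with probability

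$$\exp\Big\{-\sum_{r=3}^g\frac{D^r}{2r}+o(1)\Big\}=e^{-o(n)}.$$

Divide the bound of Theorem 1.1 by this probability. $\square$

## Appendix

**Lemma A.1.** *Let $\Pi$ be a homogeneous polynomial of even degree $N$ on $\mathbb C^p$, and let $Q_2(\Phi)=\sum\Phi_j^2$. Let $\Gamma:S^{p-1}\to\{\operatorname{Re}Q_2>0\}$ be smooth and homotopic within this domain to the inclusion of the real sphere. For a standard real Gaussian vector $\Phi$,*

$$|\mathbf E\,\Pi(\Phi)|\le C_\Gamma(N+p)^p(N-1)!!\,\max_\Gamma|\Pi|\,|Q_2|^{-N/2},$$

*where $C_\Gamma$ depends only on $p$, the $C^1$ norm of $\Gamma$ and $\min_\Gamma|Q_2|$.*

*Proof.* In polar coordinates, $\mathbf E\,\Pi$ is the spherical average of $\Pi$ multiplied by

$$p(p+2)\cdots(p+N-2)\le(N+p)^p(N-1)!!.$$

Up to normalization, that average is the integral over the sphere of the form

$$\Pi\,Q_2^{-(N+p)/2}\sum_j(-1)^{j-1}\Phi_j\,d\Phi_1\wedge\dots\wedge\widehat{d\Phi_j}\wedge\dots\wedge d\Phi_p.$$

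This form is holomorphic on $\{\operatorname{Re}Q_2>0\}$. It is closed by Euler's identity, because $\Pi Q_2^{-(N+p)/2}$ is homogeneous of degree $-p$. By Stokes' theorem we may integrate it over $\Gamma$ instead. $\square$

In the next lemma we use that any $l\le2n$ specified pairs belong to $\mathcal G$ with probability at most $(2/(dn))^l$.

**Lemma A.2.** *For $0<\varepsilon<1/2$ there is $k_0=k_0(d,\varepsilon)$ such that, for large $n$, the probability that $\mathcal G$ is simple and violates (a) or (b) is at most $2e^{-n}$.*

*Proof.* If (b) fails, we may delete edges to obtain such a subgraph with $v$ vertices and $l=v+\lceil\varepsilon n\rceil\le2n$ edges. Merge its components into at most $2k_0$ groups, each with at most $n/k_0$ vertices. There are at most $2^n(2k_0)^v$ choices of the groups, and at most $vd^2n/(2k_0)$ pairs of half-edges inside them. The probability is therefore at most

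$$\sum_v2^n(2k_0)^v\frac{(vd/k_0)^l}{l!}\le n4^n(3d)^{2n}k_0^{-\varepsilon n}.$$

This is at most $e^{-n}$ if $k_0$ is large enough.

For (a), put $\varepsilon'=\varepsilon/\log(d+k_0+2)$. Among more than $\varepsilon'n$ disjoint cycles, at least $j=\lceil\varepsilon'n/2\rceil$ have length at most $2/\varepsilon'$. The expected number of such $j$-element families is at most

$$\frac1{j!}\Big(\sum_{i\le2/\varepsilon'}(2d)^i\Big)^j,$$

which is at most $e^{-n}$ for large $n$. $\square$

**Lemma A.3.** *Consider a uniform pairing of at most $dn$ points, and disjoint classes of sizes $h_1,\dots,h_j$. The probability that no pair lies inside a class is at most*

$$\exp\Big\{-\frac1{2dn}\sum_i\binom{h_i}2\Big\}.$$

*Proof.* Expose the partner of a point in a largest class, of size $h$. The partner lies outside that class with probability at most $e^{-(h-1)/(dn)}$. In that case, removing the pair decreases $\sum\binom{h_i}2$ by at most $2(h-1)$. The claim follows by induction. $\square$

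**Lemma A.4.** *Let $v=\alpha n$ and $v\le l\le v+\varepsilon n$. For large $n$, the expected number of cores of $\mathcal G$ with $v$ vertices and $l$ edges is at most $D^{\alpha n}e^{-n\Lambda(\alpha)+no_\varepsilon(1)}$.*

*Proof.* At most $2\varepsilon n$ vertices of such a core have degree greater than $2$. Its set of $2l$ half-edges can therefore be chosen in at most $\binom nv\binom d2^ve^{no_\varepsilon(1)}$ ways. A given set of $2l$ half-edges is paired within itself with probability $\binom{dn/2}l/\binom{dn}{2l}$.

Let $\mathsf H$ be the binary entropy function, with natural logarithms. By Stirling's formula and the uniform continuity of $\mathsf H$, the logarithm of the expectation, divided by $n$, is at most

$$\mathsf H(\alpha)+\alpha\log\frac{dD}2-\frac d2\,\mathsf H\Big(\frac{2\alpha}d\Big)+o_\varepsilon(1)=\alpha\log D-\Lambda(\alpha)+o_\varepsilon(1).\qquad\square$$
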